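\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\Csp}{\mathbb{C}}
\newcommand{\Zsp}{\mathbb{Z}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}

\title[Failure of the zero surface tension limit]{Failure of the Zero Surface Tension Limit for Unstable Hele-Shaw Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-phase Hele-Shaw, or Muskat, problem in the unstable regime, where air displaces a viscous fluid. We prove that a solution without surface tension need not be the smooth limit of the solutions with small surface tension and the same initial data, even if it is real analytic for all time. Smooth convergence fails once the interface overtakes the mirror image of a critical point of its initial Riemann map, as predicted by Tanveer and by Siegel and Tanveer. This happens for every noncircular elliptical bubble and for every Saffman finger of relative width less than $1/2$. For ellipses we also show that, on a fixed time interval, the curvature cannot stay bounded as the surface tension tends to zero.
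\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper deals with a viscous fluid in a Hele-Shaw cell, or in a two dimensional porous medium, which is being pushed out by air. In suitable units the velocity $v$ and the pressure $p$ obey Darcy's law
\begin{equation}\label{eq:Darcy}
v=-\nabla p,\qquad \nabla\cdot v=0\qquad\text{in }\Omega(t).
\end{equation}
The interface moves with the fluid, and the pressure on it is $-\ep\kappa$, where $\kappa$ is the curvature and $\ep\geq0$ is the surface tension. On an interface that advances into the fluid with speed $V>0$, a ripple of wave number $k$ grows at the rate $V|k|-\ep|k|^3$. This is the Saffman--Taylor instability \cite{SaTa58}. For $\ep>0$ the problem is locally well posed, see e.g.\ \cite{DuRo84,EsSi97}. For $\ep=0$ it is ill posed in Sobolev spaces, but it can be solved for analytic data and has many explicit solutions. Among them are expanding ellipses \cite{Ho86} and growing fingers \cite{Sa59}, which exist for all time. It is natural to ask whether these solutions describe a fluid with very small surface tension.

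\smallskip
\noindent\emph{Suppose that the solution with $\ep=0$ is real analytic on $[0,T]$. Is it the limit, as $\ep\to0$, of the solutions with the same initial interface?}
\smallskip

In the stable regime the limit is justified, locally in time, in \cite{Am14,FlNg21}. In the unstable regime ill-posedness does not decide the question, because the data is fixed and no noise is added. Using formal asymptotics in the complex plane, Tanveer \cite{Ta93} found that a zero of the derivative of the Riemann map emits a \emph{daughter singularity} as soon as $\ep>0$. The daughter separates from the zero and may reach the interface at a time $t_d$ that does not depend on $\ep$. Siegel and Tanveer \cite{SiTa96} and Siegel, Tanveer and Dai \cite{SiTaDa96} concluded that the limit should fail after $t_d$, and their computations and those of Ceniceros and Hou \cite{CeHo00} support this.

The closest rigorous results concern related problems. Costin and Tanveer \cite{CoTa06} analyze, for short times, the complex singularities of a modified Harry Dym equation that models a neighborhood of the zero. Xie and Tanveer \cite{XiTa03} rule out classical steady fingers of relative width less than $1/2$ for small $\ep$. As far as we know, failure of the limit has not been proved for any analytic solution of the initial value problem.

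In this paper we answer the question in the negative. For a class of solutions that includes all noncircular ellipses and all Saffman fingers of relative width less than $1/2$, we prove that smooth convergence fails on $[0,T]$ for every $T>t_d$. For ellipses we prove that on a longer, but fixed, time interval the interfaces are not even bounded in $C^{1,\alpha}$.

Our argument has a parallel in the work of Agrawal, Patel and Wu \cite{AgPaWu23} on the stable problem with $\ep=0$. They take the reciprocal of the derivative of the Riemann map as the unknown and follow the set where it degenerates. That set is rigid: in the frame used here, its points do not move. We work with the analytic continuation of the Riemann map. The reciprocal of the derivative generates the continuation, and it is the weight in our coercive estimate. The degenerate points are now mirror images of critical points, and we show that surface tension leaves a branch point pinned at the initial position of such a point. The solution with $\ep=0$ runs over this position, which solutions with small $\ep>0$ cannot do smoothly.

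The energy estimates of \cite{AgPaWu23} depend on the stable sign, while our estimates rest on the two constants theorem. We also use Richardson's moments \cite{Ri72} and the Schwarz function formulation \cite{Ho92}. With surface tension the latter has the structure of the Harry Dym equation, see \cite{Ka90}.

\smallskip
\noindent\emph{Outline}: The rest of this section sets up the equations, and Section \ref{sec:main} contains the results. In Section \ref{sec:apriori} we show that solutions which are bounded in $C^{1,\alpha}$ converge at an algebraic rate. Section \ref{sec:ellipse} treats ellipses, and Section \ref{sec:rigid} proves the general theorem. The classical estimates that we quote are stated in the appendix.

\subsection{Formulation}

We treat two geometries at once. In the \emph{radial} geometry $z\in\Csp$ and we put $\xi=z$. In the \emph{periodic} geometry $z\in\Csp/2\pi\Zsp$ and we put $\xi=e^{iz}$. An interface is a smooth Jordan curve $\Gamma$ in the $\xi$ plane, which in the periodic case encloses $\xi=0$. Its interior $B$ is the air and its exterior $\Omega$ is the fluid. Holomorphy and H\"older continuity in $B$ or $\Omega$ refer to the variable $\xi$, with $\xi=\infty$ counted as a point of $\Omega$. Lengths, areas and the derivative $\partial=d/dz$ refer to $z$.

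We orient $\Gamma$ with $B$ on its left. Let $s$ be arclength, $\tau$ the unit tangent and $n=-i\tau$ the normal pointing into the fluid, so that $\tau_s=-\kappa n$. For a function $\phi$ on $\Gamma$ we write $\partial\phi=\bar\tau\phi_s$, which agrees with $d/dz$ on holomorphic functions. We set
\[
u=\partial\bar z=\bar\tau^2,\qquad [\tau]_\alpha=\sup_{s\ne s'}\frac{|\tau(s)-\tau(s')|}{|s-s'|^\alpha}.
\]

A H\"older function on $\Gamma$ splits uniquely as $\phi=P\phi+Q\phi$, where $P\phi$ is holomorphic in $B$, and $Q\phi$ is holomorphic in $\Omega$ and vanishes at $\infty$. For $z_0\in B$,
\begin{equation}\label{eq:P}
P\phi(z_0)=\frac1{2\pi i}\oint_\Gamma h_0(z-z_0)\phi(z)\,dz,
\end{equation}
with $h_0(z)=1/z$ in the radial case and $h_0(z)=i/(1-e^{-iz})$ in the periodic case. Integration by parts gives $\partial P=P\partial$. If $\phi$ is holomorphic near $\Gamma$, then $P\phi$ and $Q\phi$ continue across $\Gamma$ and are unchanged by small deformations of $\Gamma$.

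\subsection{The system}

A \emph{solution} on $[0,T]$ is a smooth family of interfaces $\Gamma(t)$ whose normal velocity $V$ satisfies
\begin{equation}\label{eq:main}
\begin{aligned}
&\Delta p=0\ \text{ in }\Omega(t)\setminus\{\infty\}, &&\quad p+\log|\xi|\ \text{ is bounded near }\infty,\\
&p=-\ep\kappa\ \text{ on }\Gamma(t), &&\quad V=-\partial_np\ \text{ on }\Gamma(t).
\end{aligned}
\end{equation}
In the radial case this is a bubble whose area grows at the rate $2\pi$. In the periodic case, seen from a frame moving down with unit speed, it is the one-phase Muskat problem with gravity pointing from the fluid to the air.

A \emph{reference solution} is a solution $\Gamma_0(t)$ with $\ep=0$ that is real analytic in space and time. Its quantities carry the subscript $0$. Let $Z(\cdot,t)$ be a Riemann map from $\{|\zeta|>1\}$ onto $\Omega_0(t)$ that fixes $\infty$, and put
\[
g=(\zeta Z_\zeta)\circ Z^{-1}.
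\]
Then $p_0=-\log|Z^{-1}|$. Hence $g=n_0/V_0$ on $\Gamma_0(t)$, we have $V_0=1/|g|>0$, and the system reduces to
\begin{equation}\label{eq:PG}
\Real\big(Z_t\,\overline{\zeta Z_\zeta}\big)=1\qquad\text{for }|\zeta|=1.
\end{equation}

Let $S(\cdot,t)$ be the Schwarz function of $\Gamma_0(t)$, that is, the holomorphic function near $\Gamma_0(t)$ which equals $\bar z$ on it. In the periodic case $S-z$ is periodic. Since $\partial S=\bar\tau_0^2=-\bar n_0^2$ on $\Gamma_0(t)$, we have
\begin{equation}\label{eq:dist}
\bar z-S(z,t)=2w\,\bar n_0(z_0)+O(w^2)\qquad\text{for }z=z_0+wn_0(z_0),\ z_0\in\Gamma_0(t).
\end{equation}
Differentiating in time gives $S_t=2V_0\bar n_0$ on $\Gamma_0(t)$, and therefore
\begin{equation}\label{eq:St}
S_t=2/g.
\end{equation}
The right side is holomorphic in the whole fluid, and the fluid domains shrink. So we may integrate \eqref{eq:St} backward from the time at which $\Gamma_0$ passes through $z$. This continues $S$, analytically in $(z,t)$, to all $z\in\overline{B_0(T)}\setminus B_0(t)$. We extend $u_0$ to this set by $u_0=\partial S$. As $S(Z(\zeta))=\overline{Z(1/\bar\zeta)}$, we get
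\begin{equation}\label{eq:u0}
u_0(Z(\zeta))=-\frac{\overline{Z_\zeta(1/\bar\zeta)}}{\zeta^2Z_\zeta(\zeta)}.
\end{equation}
Thus the zeros of $u_0$ are the mirror images of the critical points of the continued Riemann map. Near $\Gamma_0(t)$ we extend the tangent by $\tau_0=u_0^{-1/2}$.

\section{Main Results}\label{sec:main}

We first describe the reference solutions to which the results apply.

\begin{definition}\label{def:overtake}
A reference solution \emph{overtakes a zero before time $T$} if the set
\[
\big\{(z,t):\ 0\le t\le T,\ z\in\overline{B_0(T)}\setminus B_0(t),\ u_0(z,t)=0\big\}
\]
is a nonempty finite union of curves $\{(z_j(t),t):0\le t\le t_j\}$, with $t_j>0$, such that:
\begin{enumerate}
\item $z_j(t)$ is a simple zero of $u_0(\cdot,t)$, and $\dot z_j(t)\ne0$;
\item the $z_j$ are disjoint simple arcs, with $z_j(t)\in B_0(T)$ for $t<t_j$ and $z_j(t_j)\in\Gamma_0(T)$.
\end{enumerate}
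\end{definition}

In other words, the zeros run ahead of the interface, but the interface passes over the place where one of them started. The first time it does so is the daughter singularity time $t_d$.

\begin{thm}\label{thm:main}
Let $\Gamma_0$ be a reference solution that overtakes a zero before time $T$. Let $0<\alpha<1$ and $0\le\sigma<\frac12$. Then there is no sequence $\ep\to0$ along which \eqref{eq:main} has solutions on $[0,T]$ with initial interface $\Gamma_0(0)$ such that
\begin{equation}\label{eq:H1}
\sup_{\ep}\sup_{t\in[0,T]}[\tau]_\alpha<\infty
\end{equation}
and
\begin{equation}\label{eq:H2}
\sup_{\ep}\sup_{t\in[0,T]}\ep^{\sigma k}\|\partial_s^k\tau\|_\infty<\infty\qquad\text{for every }k\ge1.
\end{equation}
In particular no such sequence of solutions converges to $\Gamma_0$ in $C^\infty$, uniformly on $[0,T]$.
\end{thm}

The exponent $\frac12$ corresponds to the capillary length $\sqrt\ep$, at which the growth rate $V|k|-\ep|k|^3$ changes sign. So the interface must lose its $C^{1,\alpha}$ bound, or develop structure on a scale smaller than $\ep^\sigma$ for every $\sigma<\frac12$, or break down. We now check the hypothesis for the two classical families. In both cases \eqref{eq:PG} follows by direct substitution.

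\medskip
\noindent\textbf{Ellipses.} In the radial geometry let $0<m<1$ and
\begin{equation}\label{eq:ellipse}
Z=R(t)\Big(\zeta+\frac m\zeta\Big),\qquad R(t)^2=1+\frac{2t}{1-m^2}.
\end{equation}
Then $u_0=(m\zeta^2-1)/(\zeta^2-m)$. The zeros are simple and lie at $z=\pm R(t)z_*$, where $z_*=m^{-1/2}+m^{3/2}$. The vertices $\pm(1+m)R(t)$ reach $\pm z_*$ at the time $t_d$ given by
\[
R(t_d)=\frac{1+m^2}{\sqrt m\,(1+m)}.
\]

\medskip
\noindent\textbf{Saffman fingers.} In the periodic geometry let $0<\lambda<1$ and $\nu=1-2\lambda$. Put
\begin{equation}\label{eq:finger}
Z=-i\Big(\log(\rho\zeta)+(1+\nu)\log\frac{1+\rho/\zeta}{1-\rho^2}\Big),
\end{equation}
where $\rho(0)\in(0,1)$ is arbitrary and $\log\rho-\frac12(1-\nu^2)\log(1-\rho^2)-t$ is constant. Then $\rho$ increases to $1$. The function $i\zeta Z_\zeta=(\zeta-\nu\rho)/(\zeta+\rho)$ has positive real part for $|\zeta|\ge1$, so the interface is an analytic graph for all $t\geq0$. It develops into a finger of relative width $\lambda$ whose tip $Z(1,t)$ tends to $-i\infty$. By \eqref{eq:u0},
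\[
u_0=\frac{(1-\nu\rho\zeta)(\zeta+\rho)}{(1+\rho\zeta)(\zeta-\nu\rho)}.
\]
If $\lambda<\frac12$, then $\nu>0$ and the only zero in the fluid is at
\[
z=-i\Big(\log\frac1\nu+(1+\nu)\log\frac{1+\nu\rho^2}{1-\rho^2}\Big).
\]
It lies on the axis of the finger and moves down with nonzero speed. The tip reaches its initial position at a finite time $t_d$.

\begin{cor}\label{cor:examples}
For the ellipses \eqref{eq:ellipse}, and for the fingers \eqref{eq:finger} with $\lambda<\frac12$, the conclusion of Theorem \ref{thm:main} holds for every $T>t_d$.
\end{cor}

For fingers with $\lambda\geq\frac12$ no zero is ever overtaken, in agreement with the special role of the width $\frac12$ in \cite{SaTa58}. For ellipses we can drop \eqref{eq:H2} if we wait longer.

\begin{thm}\label{thm:ellipse}
Let $0<m<1$ and $0<\alpha<1$. There is $T=T(m,\alpha)<\infty$ with the following property. For every $M$ there is $\ep_0>0$ such that, if $0<\ep<\ep_0$, every solution of \eqref{eq:main} on $[0,T]$ starting from the ellipse \eqref{eq:ellipse} satisfies
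\[
\sup_{t\in[0,T]}[\tau]_\alpha>M .
\]
In particular, unless the solutions cease to exist before time $T$, we have $\sup_{[0,T]}\|\kappa\|_\infty\to\infty$ as $\ep\to0$.
\end{thm}

By contrast, the curvature of the reference solution \eqref{eq:ellipse} decreases in time.

\begin{rem}
The formal theory also predicts that the limit holds before $t_d$, and that after $t_d$ the position of the interface is changed by an amount of order one. We prove neither of these statements. For ellipses, Proposition \ref{prop:norate} excludes any algebraic rate of convergence in $W^{1,1}$ on long time intervals.
\end{rem}

\section{A priori estimates}\label{sec:apriori}

From now on $\Gamma_0$ is a reference solution on $[0,T]$, and $\Gamma$ is a solution with surface tension $\ep$ and $\Gamma(0)=\Gamma_0(0)$. The parameter $\ep$ runs through a sequence tending to zero and is omitted from the notation. We write $X\lesssim Y$ if $X\le CY$ for small $\ep$, with $C$ independent of $\ep$ and $t$.

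Fix a closed disc $\Delta\subset B_0(0)$. Fix $\delta_0>0$ so small that the $2\delta_0$-neighborhood of each $\Gamma_0(t)$ misses $\Delta$ and carries normal coordinates, and that $S$, $Z^{-1}$, $g^{\pm1}$ and $\tau_0$ are holomorphic on it. We call $\Gamma(t)$ a \emph{graph} if
\[
\Gamma(t)=\{z+w(z,t)\,n_0(z,t):z\in\Gamma_0(t)\},\qquad \|w\|_\infty\le\delta_0 .
\]
In that case we define, with the projections taken on $\Gamma(t)$,
\begin{equation}\label{eq:f}
\phi=\bar z-S,\qquad f=P\phi,\qquad \Tcal=P\tau .
\end{equation}
Note that $f(\cdot,0)=0$ and $\partial f=P(u-u_0)$.

\subsection{The evolution of $f$}

The next identity is Richardson's moment law with surface tension.

\begin{lem}\label{lem:moment}
As long as $\Gamma(t)$ is a graph, we have $\oint_{\Gamma}\phi\,dz=0$ and
\begin{equation}\label{eq:ft}
\partial_tf=2i\ep\,\partial^2\Tcal\qquad\text{in }B(t).
\end{equation}
\end{lem}

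\begin{proof}
Let $h$ be holomorphic outside a compact subset of $B(t)\cap B_0(t)$, including at $\infty$. Green's identity in the fluid, together with $\partial_nh=h'n$ and $\kappa n\,ds=-d\tau$, gives
\[
\oint_\Gamma hV\,ds=2\pi h(\infty)-\oint_\Gamma p\,h'n\,ds=2\pi h(\infty)+\ep\oint_\Gamma h''\tau\,dz .
\]
The same formula holds on $\Gamma_0$ with $\ep=0$. Since $\phi$ vanishes on $\Gamma_0$ and $\partial_{\bar z}\phi=1$, Stokes' theorem gives
\[
\oint_\Gamma h\phi\,dz=2i\int(\chi_{B}-\chi_{B_0})\,h\,dA .
\]
Therefore
\[
\frac{d}{dt}\oint_\Gamma h\phi\,dz=2i\Big(\oint_\Gamma hV\,ds-\oint_{\Gamma_0}hV_0\,ds\Big)=2i\ep\oint_\Gamma h''\tau\,dz .
\]
Taking $h=1$ proves the first claim. Taking $h=h_0(\cdot-z_0)$ proves \eqref{eq:ft} on $\Delta$, and both sides of \eqref{eq:ft} are holomorphic in $B(t)$.
\end{proof}

\subsection{Quantities controlled by $f$}

We now show that $f$ controls the position of the interface. The argument is M.~Riesz's proof of the conjugate function inequality, with the weight $1/g$.

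\begin{lem}\label{lem:coercive}
For every integer $k\ge1$ there is $\delta_k\in(0,\delta_0]$ such that, if $\Gamma(t)$ is a graph with $\|w\|_{C^1}\le\delta_k$, then
\[
\|w\|_\infty\lesssim\|f\|_{L^\infty(\Gamma)}^{2k/(2k+1)} .
\]
\end{lem}

\begin{proof}
The function $g\,Q\phi$ is holomorphic in $\Omega$ and vanishes at $\infty$. In the periodic case this holds because $g$ is bounded. In the radial case $g=O(z)$, while $Q\phi=O(z^{-2})$ because $\oint\phi\,dz=0$. Since $dz/g=d\zeta/\zeta$ and $Q\phi=\phi-f$, we get
\begin{equation}\label{eq:Riesz}
\oint_\Gamma\big(g\phi-gf\big)^{2k}\,\frac{dz}{ig}=0 .
\end{equation}
By \eqref{eq:dist} and the relation $g=|g|n_0$ on $\Gamma_0$, we have on $\Gamma$
\[
g\phi=2|g|\,w\,(1+O(\delta_k)),\qquad \frac{dz}{ig}=(1+O(\delta_k))\frac{ds}{|g|}.
\]
If $\delta_k$ is small, the real part of $\oint(g\phi)^{2k}dz/(ig)$ is therefore at least a positive multiple of $\int w^{2k}ds$. Expanding \eqref{eq:Riesz} gives
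\[
\int w^{2k}\,ds\lesssim\int|f|\,(|w|+|f|)^{2k-1}\,ds,
\]
and so $\|w\|_{L^{2k}}\lesssim\|f\|_{L^\infty(\Gamma)}$. Finally $\|w\|_\infty^{2k+1}\lesssim\|w\|_{L^{2k}}^{2k}$, because $w$ has bounded slope.
\end{proof}

\subsection{Closing the estimate}

Given $T_1<T$, choose $T_1<T_2<T_3<T$. Let $\theta>0$ be the minimum over $\overline{B_0(T_2)}$ of the harmonic measure of $\Delta$ in $B_0(T_3)\setminus\Delta$, extended by $1$ on $\Delta$.

\begin{prop}\label{prop:rate}
Assume \eqref{eq:H1}. Then for small $\ep$ the curves $\Gamma(t)$, $t\in[0,T]$, are graphs, $w$ is bounded in $C^{1,\alpha}$, and $\sup_{[0,T]}\|w\|_{C^1}\to0$. Moreover
\begin{equation}\label{eq:rate}
\sup_{t\in[0,T_1]}\|w\|_\infty\lesssim\ep^{\frac23\min\{\theta,\frac13\}} .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1:} We first prove convergence without a rate. Let $[0,t_\ep]$ be the largest subinterval of $[0,T]$ on which $\Gamma$ is a graph with $\|w\|_{C^1}\le\delta_1/2$. On this interval $w$ is bounded in $C^{1,\alpha}$ by \eqref{eq:H1}. By Lemma \ref{lem:Privalov}, the functions $f$, $\partial f$ and $\Tcal$ are bounded in $C^\alpha(\overline{B(t)})$. Cauchy's estimates give
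\begin{equation}\label{eq:Tinterior}
|\partial^l\Tcal(z,t)|\lesssim\dist(z,\Gamma(t))^{-l}\qquad\text{for }z\in B(t),\ l\geq0 .
\end{equation}
Hence Lemma \ref{lem:moment} yields
\begin{equation}\label{eq:fsmall}
|f|\lesssim\ep\qquad\text{on }\Delta .
\end{equation}

The domains $B(t)$ are uniformly Lipschitz. So Lemma \ref{lem:two} and Harnack's inequality show that $f\to0$ uniformly at the points whose distance to $\Gamma(t)$ exceeds any fixed positive number. By equicontinuity, $f\to0$ uniformly on $\overline{B(t)}$, for $t\le t_\ep$. Lemma \ref{lem:coercive} with $k=1$ gives $\|w\|_\infty\to0$, and interpolation gives $\|w\|_{C^1}\to0$. Thus $t_\ep=T$ for small $\ep$.

\textbf{Step 2:} We now use the time $T$ to gain a rate at earlier times. For small $\ep$ the function $f(\cdot,T)$ is holomorphic and bounded in $B_0(T_3)$. By \eqref{eq:fsmall} and Lemma \ref{lem:two},
\begin{equation}\label{eq:fT}
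|f(\cdot,T)|\lesssim\ep^\theta\qquad\text{on }B_0(T_2).
\end{equation}

We do not know that $B(t)$ increases with $t$, so we select a convenient time. Let $\omega(t)=\|w(\cdot,t)\|_\infty$ and $v_0=\min V_0>0$. Given $t_0\le T_1$, let $t$ maximize $\omega(t)-v_0t$ on $[t_0,T]$. Then $\omega(t_0)\le\omega(t)$ and $t\le T_1+o(1)$, and
\begin{equation}\label{eq:slow}
\omega(t')\le\omega(t)+v_0(t'-t)\qquad\text{for }t'\in[t,T].
\end{equation}

Put $d=2\omega(t)+\ep^{1/3}$. Let $z\in B_0(t)$ be at distance $d$ from $\Gamma_0(t)$. For $t'\ge t$ its distance to $\Gamma_0(t')$ is at least $d+v_0(t'-t)$. So by \eqref{eq:slow} it lies in $B(t')$, at distance at least $d/2$ from $\Gamma(t')$. Integrating \eqref{eq:ft} over $[t,T]$ and using \eqref{eq:Tinterior} and \eqref{eq:fT}, we find
\[
|f(z,t)|\lesssim\ep^\theta+\ep d^{-2},\qquad|\partial f(z,t)|\lesssim\ep^\theta+\ep d^{-3}.
\]
Every point of $\Gamma(t)$ is joined to such a point $z$ by a normal segment in $\overline{B(t)}$ of length at most $2d$. Since $\partial f$ is bounded in $C^\alpha$, Taylor's formula gives
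\[
\|f\|_{L^\infty(\Gamma(t))}\lesssim\ep^\theta+\ep d^{-2}+d^{1+\alpha}\lesssim\ep^{\min\{\theta,\frac13\}}+\omega(t)^{1+\alpha}.
\]
Apply Lemma \ref{lem:coercive} with $k$ so large that $(1+\alpha)\frac{2k}{2k+1}>1$. As $\omega(t)\to0$, the last term is absorbed into the left side. Since $\frac{2k}{2k+1}\ge\frac23$ and $\omega(t_0)\le\omega(t)$, this proves \eqref{eq:rate}.
\end{proof}

\section{Expanding ellipses}\label{sec:ellipse}

In this section $\Gamma_0$ is given by \eqref{eq:ellipse}. Let $r(t)=\frac12(1-m)R(t)$, which is half of the minor semiaxis, and take $\delta_0\le r(0)/2$. Define $t_1$ by $r(t_1)=2z_*$.

\begin{prop}\label{prop:norate}
Let $\gamma>0$, and let $T>t_1$ be so large that
\begin{equation}\label{eq:Tlarge}
\log\frac{z_*}{r(0)}<\gamma\log\frac{r(T)}{2z_*}.
\end{equation}
Suppose that the curves $\Gamma(t)$, $t\in[0,T]$, are graphs whose lengths are bounded uniformly in $\ep$ and $t$. Then for small $\ep$,
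\[
W\coloneqq\int_0^{t_1}\|w(\cdot,t)\|_{W^{1,1}}\,dt\ \ge\ \ep^\gamma .
\]
\end{prop}

\begin{proof}
For odd $k\ge3$ consider the Taylor coefficients at the origin of $P\tau$ and $P\tau_0$, namely
\[
c_k(t)=\frac1{2\pi i}\oint_{\Gamma(t)}\frac{\tau\,dz}{z^{k+1}},\qquad
c_k^0(t)=\frac1{2\pi i}\oint_{\Gamma_0(t)}\frac{\tau_0\,dz}{z^{k+1}} .
\]
The constants in this proof do not depend on $k$.

\textbf{Step 1:} We bound the reference coefficients from below. At $t=0$,
\[
\tau_0=i\zeta\,(1-m\zeta^{-2})^{1/2}(1-m\zeta^2)^{-1/2}.
\]
This is an odd function of $z$. It is holomorphic outside the ellipse except on the real rays $|z|\geq z_*$, and it is bounded near $\infty$. On the two sides of a ray it takes opposite real values of modulus at least $1$, and it has integrable singularities at $\pm z_*$. Collapsing the contour onto the rays, whose contributions add for odd $k$, gives
\[
|c_k^0(0)|=\frac2\pi\int_{z_*}^\infty\frac{|\tau_0(x+i0)|}{x^{k+1}}\,dx\ge\frac{2}{\pi k}\,z_*^{-k}.
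\]
By scaling, $c_k^0(t)=R(t)^{-k}c_k^0(0)$. Also $\int_0^TR^{-k}dt\gtrsim1/k$. Hence
\begin{equation}\label{eq:signal}
\Big|\int_0^Tc_k^0\,dt\Big|\gtrsim k^{-2}z_*^{-k}.
\end{equation}

\textbf{Step 2:} We bound the same quantity from above. The function $f(\cdot,T)$ is bounded on $|z|\le r(T)$. By Lemma \ref{lem:moment}, its Taylor coefficient of order $k-2$ is $2i\ep k(k-1)\int_0^Tc_k\,dt$. So
\[
\Big|\int_0^Tc_k\,dt\Big|\lesssim\ep^{-1}r(T)^{-k}.
\]
In the definition of $c_k^0$ we may move the contour to $\Gamma(t)$. This gives
\[
|c_k-c_k^0|\lesssim r(t)^{-k}\int_{\Gamma(t)}|\tau-\tau_0|\,ds\lesssim r(t)^{-k}\|w\|_{W^{1,1}},
\]
and $\|w\|_{W^{1,1}}$ is bounded because the lengths are. Splitting the time integral at $t_1$ and using \eqref{eq:signal}, we obtain
\begin{equation}\label{eq:three}
k^{-2}z_*^{-k}\lesssim\ep^{-1}r(T)^{-k}+(2z_*)^{-k}+W\,r(0)^{-k}.
\end{equation}

Let $k$ be the least odd integer with $(r(T)/2z_*)^k\ge\ep^{-1}$. Then $k\to\infty$ as $\ep\to0$, and the first two terms on the right of \eqref{eq:three} are $O((2z_*)^{-k})$. They are absorbed by the left side, and so $W\gtrsim k^{-2}(r(0)/z_*)^k$. By \eqref{eq:Tlarge} this implies $W\geq\ep^\gamma$ for small $\ep$.
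\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ellipse}]
Take $T_1=t_1$, $T_2=t_1+1$ and $T_3=T/2$. The sets $B_0(T/2)$ exhaust the plane as $T\to\infty$, so the harmonic measure $\theta$ tends to $1$. Fix $T$ so large that $\theta\ge\frac13$ and \eqref{eq:Tlarge} holds with $\gamma=\alpha/10$.

If the theorem fails, then \eqref{eq:H1} holds along a sequence $\ep\to0$. Proposition \ref{prop:rate} gives $\|w\|_\infty\lesssim\ep^{2/9}$ on $[0,t_1]$. Interpolating with the $C^{1,\alpha}$ bound, we get
\[
\|w\|_{C^1}\lesssim\ep^{\frac29\cdot\frac{\alpha}{1+\alpha}}\le\ep^{\alpha/9}\qquad\text{on }[0,t_1].
\]
This contradicts Proposition \ref{prop:norate}. The statement on the curvature follows from $[\tau]_\alpha\le2\|\kappa\|_\infty^\alpha$.
\end{proof}

\section{Rigidity of the daughter singularity}\label{sec:rigid}

This section contains the proof of Theorem \ref{thm:main}. We assume \eqref{eq:H1} and \eqref{eq:H2} along a sequence, and we may take $\sigma>0$. We will show that $\ep^{-1}\partial f$, which is holomorphic in the air, converges quickly to a function that has a branch point there.

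\subsection{The branch point}

Let
\[
K_t=\bigcup_j\{z_j(t'):t\le t'\le t_j\}.
\]
These compact sets decrease with $t$. Since $|u_0|=1$ on the interface, they stay at a positive distance from $\overline{B_0(t)}$. The set $B_0(T)\setminus K_t$ is simply connected, and $u_0(\cdot,t)$ has no zeros in its part outside $B_0(t)$. So $\tau_0(\cdot,t)$ continues to a single valued function on that part. Consequently $\Tcal_0=P\tau_0$ continues holomorphically to $B_0(T)\setminus K_t$, by the formula $\Tcal_0=\tau_0-Q\tau_0$. For $0<T'<T$ define
\begin{equation}\label{eq:F}
F_{T'}=2i\int_0^{T'}\partial^3\Tcal_0(\cdot,t)\,dt\qquad\text{on }B_0(T)\setminus K_0 .
\end{equation}

Let $z_*=z_1(0)$. By Definition \ref{def:overtake}, both $\partial u_0$ and $\partial_tu_0$ are nonzero at $(z_*,0)$. Hence the equation $u_0(z,y(z))=0$ defines a holomorphic coordinate $y$ near $z_*$, with $y(z_*)=0$. In this coordinate, near $z_*$ and for small $t$, the set $K_t$ is the ray $y\ge t$.

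\begin{lem}\label{lem:branch}
There is a closed disc $\Ncal=\{|y|\le y_0\}\subset B_0(T)$ such that, for every $T'\in[T/2,T)$,
\[
F_{T'}=(-y)^{-5/2}H+H_{T'}\qquad\text{on }\Ncal\setminus K_0=\Ncal\setminus\{y\geq0\}.
\]
Here $H$ and $H_{T'}$ are holomorphic near $\Ncal$, and $H$ has no zeros in $\Ncal$.
\end{lem}

\begin{proof}
Near $(z_*,0)$ we can write $\tau_0=(t-y)^{-1/2}\sum_{l\ge0}b_l(z)(t-y)^l$. The $b_l$ are holomorphic, $b_0(z_*)\ne0$, and the root is the principal one. Fix a small $t_*>0$, and then let $y_0$ be much smaller than $t_*$. For $t\ge t_*$ the function $\Tcal_0$ is holomorphic near $\Ncal$. For $t\le t_*$ the same is true of $Q\tau_0$. The remaining contribution to $\int_0^{T'}\Tcal_0\,dt$ is
\[
\int_0^{t_*}\tau_0\,dt=\bigg[(t-y)^{1/2}\sum_{l\geq 0}\frac{b_l\,(t-y)^l}{l+\frac12}\bigg]_{t=0}^{t=t_*}.
\]
The upper limit gives a holomorphic function. The lower limit gives $(-y)^{1/2}$ times a holomorphic function that does not vanish at $z_*$. Differentiate three times and shrink $\Ncal$.
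\end{proof}

Choose a path in $B_0(T)\setminus K_0$ from $B_0(0)$ to the slit disc $\Ncal\setminus K_0$. Then fix $T_1\in(T/2,T)$ so that $B_0(T_1)$ contains $\Ncal$ and this path.

\subsection{Approximate analytic continuation}

Choose $0<\beta<\alpha$ with $\sigma(1+\beta)<\frac12$, and put
\[
\ell=\ep^{\sigma(1+\beta)},\qquad q=\ep\,\ell^{-2}|\log\ep| .
\]
Then $q$ is bounded by a positive power of $\ep$. For functions on $\Gamma(t)$ we use the norms
\[
\|\psi\|_k=\sum_{l=0}^k\ell^{\,l}\,\|\partial^l\psi\|_{C^\beta(\Gamma(t))}.
\]
By \eqref{eq:H2} and interpolation, $\partial^l\tau$ and $\partial^l\bar\tau$ are $O(\ep^{-\sigma(l+\beta)})$ in $C^\beta$ for $l\ge1$. For $l=0$ they are bounded, by \eqref{eq:H1}. Together with the Leibniz rule, Lemma \ref{lem:Privalov} and $\partial P=P\partial$, this gives for every $k$
\begin{equation}\label{eq:algebra}
\|\tau\|_k+\|\bar\tau\|_k\lesssim1,\qquad
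\|\psi_1\psi_2\|_k\lesssim\|\psi_1\|_k\|\psi_2\|_k,\qquad
\|P\psi\|_k\lesssim\|\psi\|_k .
\end{equation}

\begin{lem}\label{lem:monotone}
For small $\ep$ we have $V\gtrsim1$. Hence $B(t)\subset B(t')$ and $\dist(B(t),\Gamma(t'))\gtrsim t'-t$ for $t\le t'$.
\end{lem}

\begin{proof}
In the notation of Lemma \ref{lem:Kellogg}, $V=\partial_nG+\ep\,\partial_n\mathcal H\kappa$. The first term is bounded below. Since $\kappa=-i\partial\tau$, the second term is $O(\ep\|\kappa\|_{C^{1,\beta}})=O(\ep\ell^{-2})=o(1)$.
\end{proof}

Write
\[
a=P(u-u_0)=\partial f,\qquad b=Q(u-u_0),
\]
so that $u=u_0+a+b$ on $\Gamma(t)$. By Proposition \ref{prop:rate}, interpolation and Lemma \ref{lem:Privalov}, there is $c\in(0,1)$ such that for $t\le T_1$,
\begin{equation}\label{eq:c}
\|\tau-\tau_0\|_{C^\beta(\Gamma)}+\|a\|_{C^\beta(\overline B)}+\|b\|_{C^\beta(\overline\Omega)}\lesssim\ep^c .
\end{equation}
The exponent $c$ is fixed from now on. By Lemmas \ref{lem:moment} and \ref{lem:monotone}, for $t\le T'\le T$,
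\begin{equation}\label{eq:backward}
a(\cdot,t)=a(\cdot,T')-2i\ep\int_t^{T'}\partial^3\Tcal(\cdot,t')\,dt'\qquad\text{in }B(t).
\end{equation}

We will iterate \eqref{eq:backward} to continue $a$ into the fluid, up to an error of arbitrarily high order in $\ep$. For small $\delta>0$ and $0\le t\le T_1-2\delta$, let
\[
D_\delta(t)=\{z\in B_0(T_1-\delta):\ \dist(z,K_t)>\delta\}.
\]
These sets increase with $t$. Each contains a neighborhood of $\overline{B_0(t)}$ whose size depends only on $\delta$.

\begin{prop}\label{prop:continuation}
Let $N\ge0$, and let $\delta>0$ be small. For small $\ep$ there are functions $a_N(\cdot,t)$, holomorphic in $D_\delta(t)$ and continuous in $t\in[0,T_1-2\delta]$, such that
\begin{equation}\label{eq:induction}
\sup_{D_\delta(t)}|a_N|\lesssim\ep^c,\qquad\|a_N-a\|_k\lesssim q^N\quad\text{for every }k .
\end{equation}
If $N\ge1$ and $T'=T_1-\delta/2$, then moreover
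\begin{equation}\label{eq:attime0}
a_N(\cdot,0)=a(\cdot,T')-\ep F_{T'}+O(\ep^{1+c})\qquad\text{on }D_\delta(0).
\end{equation}
The constants depend on $N$, $\delta$ and $k$.
\end{prop}

\begin{proof}
For $N=0$ take $a_0=0$ and use \eqref{eq:algebra}. Suppose that the claim holds for some $N$ and all small $\delta$. Given $\delta$, let $a_N$ be the function associated with $\delta/4$. It is defined for $t\le T'$.

\textbf{Step 1:} We continue the tangent. On $D_{\delta/4}(t)\setminus B(t)$ the function $\tau_0$ is bounded, and $a_N+b=O(\ep^c)$. So we may define there
\[
\tau_N=\tau_0\big(1+\tau_0^2(a_N+b)\big)^{-1/2}.
\]
Let $\Tcal_N=P\tau_N$ in $B(t)$, and let $\Tcal_N=\tau_N-Q\tau_N$ in $D_{\delta/4}(t)\setminus B(t)$. The two definitions agree on $\Gamma(t)$. By Morera's theorem, $\Tcal_N$ is holomorphic in $D_{\delta/4}(t)$.

By \eqref{eq:c}, \eqref{eq:induction} and Cauchy's estimates, $\tau_N-\tau_0$ is $O(\ep^c)$, both uniformly and in $C^\beta(\Gamma(t))$. The function $\Tcal_0$ is given by the same two formulas with $\tau_0$ in place of $\tau_N$. So Lemma \ref{lem:Privalov} yields
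\begin{equation}\label{eq:TN0}
|\Tcal_N-\Tcal_0|\lesssim\ep^c\qquad\text{on }D_{\delta/4}(t).
\end{equation}

On $\Gamma(t)$ we have $\tau_N^{-2}=u_0+a_N+b=\tau^{-2}+(a_N-a)$. Both $\tau_N$ and $\tau$ are close to $\tau_0$, and so
\[
\tau_N=\tau\big(1+\tau^2(a_N-a)\big)^{-1/2}.
\]
Here $a_N-a$ is uniformly small. The chain rule, \eqref{eq:algebra} and \eqref{eq:induction} give $\|\tau_N-\tau\|_k\lesssim q^N$ for every $k$. Therefore, for every $l\geq0$,
\begin{equation}\label{eq:TN}
\|\partial^l(\Tcal_N-\Tcal)\|_{C^\beta(\overline{B(t)})}\lesssim\ell^{-l}q^N .
\end{equation}

\textbf{Step 2:} For $t\le T_1-2\delta$ we define on $D_\delta(t)$
\[
a_{N+1}(\cdot,t)=a(\cdot,T')-2i\ep\int_t^{T'}\partial^3\Tcal_N(\cdot,t')\,dt' .
\]
This is well defined, because $D_\delta(t)$ is contained in $B(T')$ and lies in $D_{\delta/4}(t')$ at a positive distance from its boundary for all $t'\geq t$. By \eqref{eq:c}, \eqref{eq:TN0} and Cauchy's estimates, we obtain the first bound in \eqref{eq:induction}, as well as \eqref{eq:attime0}, for $N+1$.

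Subtracting \eqref{eq:backward} gives
\[
(a_{N+1}-a)(\cdot,t)=-2i\ep\int_t^{T'}\partial^3(\Tcal_N-\Tcal)(\cdot,t')\,dt'\qquad\text{in }B(t).
\]
We estimate the integrand in two ways. First we use \eqref{eq:TN} with $l+3$ derivatives. Second we use \eqref{eq:TN} with $l+2$ derivatives, followed by Cauchy's estimate at the distance given by Lemma \ref{lem:monotone}. The result is
\[
\|\partial^{l+3}(\Tcal_N-\Tcal)(\cdot,t')\|_{C^\beta(\Gamma(t))}\lesssim\ell^{-l-2}q^N\min\Big\{\frac1\ell,\frac1{t'-t}\Big\}.
\]
Integrating in $t'$, we conclude that
\[
\|a_{N+1}-a\|_k\lesssim\ep\,\ell^{-2}|\log\ep|\,q^N=q^{N+1}.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in the coordinate $y$. Let $y_1=y_0/2$ and $U=\{|y-y_1|<y_0/4\}$. The slit $K_0$ cuts $U$ along its real diameter. For small $d>0$ put
\[
E^\pm=\{|y-y_1|\le y_0/8,\ \pm\Imag y\ge d\}.
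\]
By symmetry, the harmonic measure of $E^\pm$ in $U\setminus E^\pm$ at $y_1$ is the same for both signs. Call it $\mu$. As $d\to0$ we have $\mu\to1$. Fix $d$ so that
\begin{equation}\label{eq:mu}
c\mu>1-\mu .
\end{equation}
Next fix $\delta$ so small that $\Ncal\subset B_0(T_1-\delta)$, that $T'=T_1-\delta/2\geq T/2$, and that $E^+$, $E^-$ and $B_0(0)$ lie in one component of $D_\delta(0)$. This is possible by the choice of $T_1$.

The two solutions have the same initial interface, so $a(\cdot,0)=0$. By \eqref{eq:induction}, the function $a_N(\cdot,0)$ is $O(q^N)$ on $B_0(0)$ and bounded on $D_\delta(0)$. Lemma \ref{lem:two} shows that it is $O(q^{N\theta'})$ on $E^\pm$, where $\theta'>0$ does not depend on $N$. Fix $N$ so large that this is $O(\ep^2)$.

Let $A_\ep=\ep^{-1}a(\cdot,T')$. This function is holomorphic in $U$, and by \eqref{eq:c} and \eqref{eq:attime0},
\begin{equation}\label{eq:final}
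|A_\ep|\lesssim\ep^{-1}\ \text{ on }U,\qquad|A_\ep-F_{T'}|\lesssim\ep^c\ \text{ on }E^+\cup E^- .
\end{equation}
By Lemma \ref{lem:branch}, the restrictions of $F_{T'}$ to the upper and lower halves of $U$ continue to bounded holomorphic functions $F^+$ and $F^-$ on $U$, and
\[
|F^+(y_1)-F^-(y_1)|=2y_1^{-5/2}|H(y_1)|\ne0 .
\]
On the other hand, apply Lemma \ref{lem:two} to $A_\ep-F^\pm$. By \eqref{eq:final} and \eqref{eq:mu},
\[
|A_\ep(y_1)-F^\pm(y_1)|\lesssim\ep^{c\mu-(1-\mu)}\to0 .
\]
So $A_\ep(y_1)$ converges to two different numbers. This contradiction proves the theorem.
\end{proof}

\section{Appendix}

We state here the classical results used above. In the first two lemmas $0<\beta\le\alpha<1$, and $\Gamma$ is a graph over some $\Gamma_0(t)$, $t\in[0,T]$, with $\|w\|_{C^{1,\alpha}}\le M$. The constants depend only on the reference solution, $M$, $\alpha$ and $\beta$.

\begin{lem}[Plemelj--Privalov, see \cite{Mu53}]\label{lem:Privalov}
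For $\psi\in C^\beta(\Gamma)$ we have
\[
\|P\psi\|_{C^\beta(\overline B)}+\|Q\psi\|_{C^\beta(\overline\Omega)}\lesssim\|\psi\|_{C^\beta(\Gamma)} .
\]
\end{lem}

\begin{lem}[Kellogg's estimates, see \cite{Wi67} and {\cite[Section 8.11]{GiTr01}}]\label{lem:Kellogg}
Let $G>0$ be the Green function of $\Omega$ with $G-\log|\xi|$ bounded at $\infty$. Let $\mathcal H\psi$ be the bounded harmonic extension of $\psi$ to $\Omega$. Then on $\Gamma$,
\[
\partial_nG\gtrsim1,\qquad|\nabla\mathcal H\psi|\lesssim\|\psi\|_{C^{1,\beta}(\Gamma)} .
\]
\end{lem}

\begin{lem}[Two constants theorem, see {\cite[Section 4.3]{Ra95}}]\label{lem:two}
Let $U$ be a bounded domain and $E\subset U$ a closed Jordan region. Let $\vartheta$ be the harmonic measure of $E$ in $U\setminus E$, which is positive. If $\psi$ is holomorphic in $U$, with $|\psi|\le M_1$ in $U$ and $|\psi|\le M_0\le M_1$ on $E$, then
\[
|\psi(z)|\le M_0^{\vartheta(z)}M_1^{1-\vartheta(z)}\qquad\text{for }z\in U\setminus E .
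\]
\end{lem}

\end{document}
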